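# Lossless Recovery of Obstacles from One Plane Wave

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schiffer's problem asks whether a sound-soft obstacle is determined by the far-field pattern of one plane wave at one wave number. We prove that this is the case for every obstacle and almost every direction of incidence. Specifically, fix a Lipschitz obstacle in $\mathbb R^n$, $n\ge2$, and a wave number. The directions for which some other Lipschitz obstacle produces the same pattern meet every circle on the unit sphere in a set of logarithmic capacity zero. Nothing is assumed about the size, position, or number of components of either obstacle. It follows that a ball is determined among all obstacles by any one plane wave, and a body of revolution by any one plane wave not parallel to its axis. We also prove that every sound-hard $C^2$ obstacle is determined by almost every choice of $n$ plane waves. Our approach adapts the zero-error recovery argument of Alberti *et al.* for lossless analog compression. The main new ingredient is a null-space property for scattered waves, proved by passing to complex directions of incidence.

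## I. Introduction

Inverse obstacle scattering is concerned with finding a compact set $D\subset\mathbb R^n$ from the far-field patterns it produces when illuminated by plane waves $e^{ikx\cdot d}$ [2]. One pattern is a function of $n-1$ variables, as is the boundary of $D$. Whether one pattern determines a sound-soft obstacle is a long-standing question known as Schiffer's problem. The available uniqueness theorems are of three kinds: they use infinitely many waves, restrict the obstacles, or compare two fixed obstacles under a random measurement.

Results of the first kind go back to Schiffer, who showed that infinitely many plane waves determine a sound-soft obstacle [3], [2, Theorem 5.1]. Kirsch and Kress [4] treated sound-hard obstacles using all directions. For general sound-hard obstacles, no theorem with finitely many plane waves appears to be known.

Results of the second kind cover small obstacles [5], obstacles close to each other [6], balls compared with balls [7], polyhedra [8]–[11], and nowhere analytic boundaries [12]. A proof without such restrictions has been announced (see [13] and the work of Ramm cited there), but later papers continue to treat the problem as open [14], [15].

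A result of the third kind is due to H. Liu [16]: two given distinct obstacles are almost surely distinguished by one random measurement. The exceptional set there depends on both obstacles. Since a given obstacle has uncountably many competitors, this does not imply that it can be recovered.

The same issue arises in lossless analog compression. Building on [17], [18], Alberti, Bölcskei, De Lellis, Koliander, and Riegler [1] handle it as follows. They fix the true signal, cover its competitors by countably many pieces, and use a probabilistic null-space property to exclude all competitors in a piece at once. Fubini's theorem then gives zero error probability for almost every measurement. Their converse uses a second principle, that a real analytic identity holds either everywhere or almost nowhere.

*Contributions.* We combine these two ideas to solve Schiffer's problem for almost every direction, with an exceptional set that depends only on the true obstacle and the wave number. Obstacles form an infinite-dimensional set, so the null-space property in [1] does not apply. We replace it by two statements, each valid outside a small set of directions. First, if the field of one direction continues analytically to a region, then so do the fields of the other directions. Second, if it vanishes on a hypersurface, then so do the others. These statements let us merge all competitors in one piece into a single obstacle, to which Schiffer's theorem applies. The same scheme shows that $n$ plane waves almost always determine a sound-hard obstacle.

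Our general theorems are almost-everywhere statements. We obtain uniqueness for prescribed directions only in the presence of rotational symmetry, and we do not claim that $n$ waves are necessary in the sound-hard case.

*Organization of the paper.* Sections II and III state the results for sound-soft and sound-hard obstacles, and Sections IV and V prove them. Appendix A constructs the countable covering. Appendices B and C collect tools from scattering theory, complex analysis, and measure theory.

*Notation.* The dimension $n\ge2$ and the wave number $k>0$ are fixed. A *solution* is a complex-valued function satisfying $\Delta u+k^2u=0$. The unit sphere $S\subset\mathbb R^n$ carries surface measure. The product $x\cdot y$ is bilinear on $\mathbb C^n$. For $w\in\mathbb C^*=\mathbb C\setminus\{0\}$, we put $\langle w\rangle=|w|+|w|^{-1}$. A *rational ball* is an open ball with rational center and radius. Constants $C$ may change from line to line.

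## II. Achievability

**Definition II.1** (Obstacle). An obstacle is the closure $D$ of a nonempty bounded open set with Lipschitz boundary such that $\mathbb R^n\setminus D$ is connected.

For $d\in S$, the *total field* $u_d=e^{ikx\cdot d}+u_d^s$ is the solution on $\mathbb R^n\setminus D$ for which $u^s_d$ satisfies the Sommerfeld radiation condition and either $u_d=0$ on $\partial D$ (sound-soft) or $\partial_\nu u_d=0$ on $\partial D$ (sound-hard). The *far-field pattern* $A_D(\cdot,d)$ is defined by

$$u_d^s(r\theta)=r^{-(n-1)/2}e^{ikr}\big(A_D(\theta,d)+O(1/r)\big),\qquad\theta\in S.\tag{1}$$

By Rellich's lemma, two obstacles have the same pattern for $d$ if and only if their total fields agree for large $|x|$. Obstacles in this section are sound-soft unless stated otherwise.

**Definition II.2** (Exceptional directions). $E(D)$ is the set of $d\in S$ for which some obstacle $D'\ne D$ satisfies $A_{D'}(\cdot,d)=A_D(\cdot,d)$.

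A *circle* in $S$ is a set $\Gamma=\{d(w):|w|=1\}$, where

$$d(w)=a+b\Big(\frac{w+w^{-1}}2\,e_1+\frac{w-w^{-1}}{2i}\,e_2\Big).\tag{2}$$

Here $e_1,e_2\in\mathbb R^n$ are orthonormal, $a\in\mathbb R^n$ is orthogonal to both, $b>0$, and $|a|^2+b^2=1$. For all $w\in\mathbb C^*$, we have $d(w)\cdot d(w)=1$ and $\overline{d(1/\bar w)}=d(w)$.

A subset of $\Gamma$ is *polar* if the corresponding parameters $w$ lie in a Borel set of logarithmic capacity zero. Countable sets and countable unions of polar sets are polar. Polar sets have Hausdorff dimension zero.

**Theorem II.1** (Achievability). For every obstacle $D$ and every circle $\Gamma\subseteq S$, the set $E(D)\cap\Gamma$ is polar. Moreover, $E(D)$ has measure zero in $S$.

*Proof.* Given in Section IV. ∎

The proof rests on two propositions about analytic continuation. Let $\mathcal P$ be the countable family of connected sets obtained by adding finitely many rational balls to a set $\{|x|>R\}$, $R\in\mathbb N$. The complement of any obstacle is an increasing union of members of $\mathcal P$.

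Fix $D$. For $P\in\mathcal P$, let $X_P$ be the set of $d\in S$ for which some solution on $P$ agrees with $u_d$ for large $|x|$. This solution is unique, and we denote it by $u_d^P$. Note that $P$ may intersect $D$.

**Proposition II.1** (Simultaneous continuation). Let $D$ be sound-soft or sound-hard. If $X_P\cap\Gamma$ is not polar, then $\Gamma\subseteq X_P$, and $(x,w)\mapsto u^P_{d(w)}(x)$ extends holomorphically to $V\times\mathbb C^*$ for some open neighborhood $V$ of $P$ in $\mathbb C^n$.

**Proposition II.2** (Null-space property). Suppose that $\Gamma\subseteq X_P$. There is a countable set $N_P\subset\Gamma$ with the following property. If $d\in\Gamma\setminus N_P$ and $u_d^P$ vanishes on a Lipschitz hypersurface $\Sigma\subset P$, then $u_e^P$ vanishes on $\Sigma$ for every $e\in\Gamma$.

These are proved in Sections IV-A and IV-B. We next record the counterpart of the zero-error theorem in [1]. Randomness refers to the Borel structure of the Hausdorff metric.

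**Corollary II.1.**

i) Every random obstacle $\mathsf D$ satisfies $\mathrm P[d\in E(\mathsf D)]=0$ for almost all $d\in S$.

ii) If $D$ is an obstacle and $\mathsf O$ a uniformly distributed rotation, then $\mathrm P[d\in E(\mathsf OD)]=0$ for every $d\in S$.

In both cases, any decoder that returns an obstacle consistent with the pattern has zero error probability.

*Proof.* Part i) follows from Theorem II.1 and Fubini's theorem, which applies by Lemma A.1. For ii), note that $E(\mathsf OD)=\mathsf OE(D)$ and that $\mathsf O^{-1}d$ is uniformly distributed on $S$. ∎

For symmetric obstacles the theorem has deterministic consequences.

**Example II.1.** If $D$ is a ball, then $E(D)$ is invariant under all rotations and has measure zero, so it is empty. Any one plane wave therefore determines a ball among all obstacles.

**Example II.2.** Let $D\subset\mathbb R^3$ be invariant under the rotations about a line. If $d\in E(D)$ were not parallel to this line, its orbit would be a circle contained in $E(D)$, contrary to Theorem II.1. Any one plane wave not parallel to the axis therefore determines $D$ among all obstacles, symmetric or not.

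## III. Sound-Hard Obstacles

Proposition II.2 fails if "$u=0$" is replaced by "$\partial_\nu u=0$". For a ball, $\partial_\nu u_d$ vanishes on every hyperplane through the center parallel to $d$, and these hyperplanes move with $d$. With $n$ directions this cannot happen.

**Proposition III.1** (Null-space property). Let $D$ be a sound-hard obstacle with $C^2$ boundary, and suppose that $X_P=S$. Almost every $(d_1,\dots,d_n)\in S^n$ has the following property. If $\Sigma\subset P$ is a $C^1$ hypersurface on which $\partial_\nu u^P_{d_j}=0$ for $j=1,\dots,n$, then $\partial_\nu u^P_e=0$ on $\Sigma$ for every $e\in S$.

Here $S^n$ denotes the $n$-fold product of $S$.

**Theorem III.1.** Let $D$ be a sound-hard obstacle with $C^2$ boundary. For almost every $(d_1,\dots,d_n)\in S^n$, the only sound-hard obstacle $D'$ with $C^2$ boundary and

$$A_{D'}(\cdot,d_j)=A_D(\cdot,d_j),\qquad j=1,\dots,n,$$

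is $D$ itself.

*Proof.* Both statements are proved in Section V. ∎

## IV. Proof of Theorem II.1 (Achievability)

We cover the set of obstacles by countably many classes, each stable under unions.

**Lemma IV.1.** There is a countable family of classes of obstacles such that:

i) if $D'\ne D$ are obstacles, some class contains $D'$ but not $D$;

ii) the closure of the union of any nonempty subfamily of a class belongs to that class;

iii) if $K_1\subseteq K_2\subseteq\cdots$ lie in one class and $K=\overline{\bigcup_m K_m}$, then $K\setminus\bigcup_mK_m\subseteq\partial K$, and every point of $\partial K$ is a limit of points $x_m\in\partial K_m$;

iv) every class is compact in the Hausdorff metric.

*Proof.* Given in Appendix A. ∎

**Lemma IV.2** (Merging competitors). Let $(D_\alpha)$ be a nonempty family of obstacles in one class, either all sound-soft, or all sound-hard with $C^2$ boundary. Let $v_\alpha$ be the total field of $D_\alpha$ for a direction $d_\alpha$. Suppose that, for all $\alpha,\beta$, the field $v_\alpha$ also satisfies the boundary condition on $\partial D_\beta\setminus D_\alpha$. Then $K=\overline{\bigcup_\beta D_\beta}$ satisfies

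$$A_K(\cdot,d_\alpha)=A_{D_\alpha}(\cdot,d_\alpha)\qquad\text{for all }\alpha.$$

*Proof.* Fix $\alpha$. Choose $\beta_1,\beta_2,\dots$ with $\bigcup_jD_{\beta_j}$ dense in $K$, and put $K_m=D_\alpha\cup D_{\beta_1}\cup\dots\cup D_{\beta_m}$. The sets $K_m$ and $K$ belong to the class, and

$$\partial K_m\subseteq\partial D_\alpha\cup\bigcup_{j\le m}(\partial D_{\beta_j}\setminus D_\alpha).\tag{3}$$

In the sound-soft case, $v_\alpha$ is continuous when extended by zero. It vanishes on every $\partial K_m$ by (3), and hence on $\partial K$ by Lemma IV.1 iii).

In the sound-hard case, $v_\alpha$ is $C^1$ up to $\partial D_\alpha$. Two Lipschitz hypersurfaces have the same tangent plane at almost every common point. Thus (3) gives $\partial_\nu v_\alpha=0$ almost everywhere on $\partial K_m$, and

$$\int_{\mathbb R^n\setminus K_m}(\nabla v_\alpha\cdot\nabla\phi-k^2v_\alpha\phi)\,dx=0,\qquad\phi\in C_c^\infty(\mathbb R^n).$$

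By Lemma IV.1 iii) and dominated convergence, the same identity holds with $K$ in place of $K_m$.

In both cases, the restriction of $v_\alpha$ to $\mathbb R^n\setminus K$ is the total field of $K$ for $d_\alpha$. ∎

We now prove the theorem. Suppose that $E(D)\cap\Gamma$ is not polar. For each $P\in\mathcal P$, remove from it the set $X_P$ if $\Gamma\not\subseteq X_P$, and the set $N_P$ otherwise. By Propositions II.1 and II.2, we have removed a polar set, so uncountably many directions remain.

For each remaining $d$, choose an obstacle $D_d\ne D$ with the same pattern as $D$, and let $v_d$ be its total field for $d$. By Lemma IV.1 i), there is an infinite set $\Lambda$ of remaining directions such that all $D_d$, $d\in\Lambda$, lie in one class that does not contain $D$.

We verify the hypothesis of Lemma IV.2. Let $d,e\in\Lambda$. Every $P\in\mathcal P$ disjoint from $D_e$ satisfies $e\in X_P$, with $u_e^P=v_e|_P$. As $e$ was not removed, $\Gamma\subseteq X_P$ for all these $P$. The functions $u_d^P$ therefore combine into a solution $\tilde u_d$ on $\mathbb R^n\setminus D_e$.

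The complement of $D_d\cup D_e$ is connected by Lemma IV.1 ii), so $\tilde u_d=v_d$ there. Hence $\tilde u_d$ vanishes on the Lipschitz hypersurface $\partial D_d\setminus D_e$. Since $d\notin N_P$, Proposition II.2 shows that $v_e$ vanishes on the part of this hypersurface lying in $P$. Letting $P$ exhaust $\mathbb R^n\setminus D_e$, we obtain $v_e=0$ on $\partial D_d\setminus D_e$.

Lemma IV.2 now yields one obstacle $K$ with $A_K(\cdot,d)=A_D(\cdot,d)$ for all $d\in\Lambda$. We have $K\ne D$ because $K$ belongs to the class. This contradicts Schiffer's theorem, Lemma B.2 i). Thus $E(D)\cap\Gamma$ is polar.

Finally, $E(D)$ is measurable by Lemma A.1 and meets every great circle in a set of length zero. Integration in polar coordinates shows that it has measure zero. ∎

### A. Proof of Proposition II.1

The argument is of the kind used in the Hartogs–Siciak theory of separately analytic functions [19].

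Let $X=\{w:|w|=1,\ d(w)\in X_P\}$, and let $Q(p,r)\subset\mathbb C^n$ be the open polydisc with center $p$ and all radii $r$. If $u$ is a solution, then $e^{kx_{n+1}}u(x)$ is harmonic. Hence there is a small $c=c(n)>0$ such that, for $p\in P$ and

$$r(p)=c\min\{1,\operatorname{dist}(p,\mathbb R^n\setminus P)\},$$

the Taylor series at $p$ of every solution on $P$ converges on $Q(p,r(p))$ and represents the solution on $Q(p,r(p))\cap\mathbb R^n\subset P$.

Call $p\in P$ *regular* if, for some $\varepsilon>0$, there is a holomorphic function $U_p$ on $Q(p,\varepsilon)\times\mathbb C^*$ such that $U_p(\cdot,w)=u^P_{d(w)}$ near $p$ for every $w\in X$. Points of large norm are regular by Lemma B.1 i).

We claim that $\varepsilon=r(p)$ is admissible at every regular point. Expand

$$U_p(x,w)=\sum_\beta c_\beta(w)(x-p)^\beta,$$

and put

$$s_\beta=|\beta|^{-1}\log|c_\beta|\quad(\beta\neq0),\qquad s=\limsup_{|\beta|\to\infty}s_\beta.$$

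By Cauchy's estimates, the subharmonic functions $s_\beta$ are locally uniformly bounded above on $\mathbb C^*$, and $s\le-\log\varepsilon$. By Lemma C.1, the regularization $s^*$ is subharmonic and bounded above on $\mathbb C^*$, hence constant (possibly $-\infty$).

On $X$ we have $s\le-\log r(p)$. Since $s=s^*$ outside a polar set and $X$ is not polar, it follows that $s^*\le-\log r(p)$ everywhere. By Lemma C.1 iii), for each $\rho<r(p)$ and each compact subset of $\mathbb C^*$, we have $|c_\beta|\le\rho^{-|\beta|}$ on that subset for all large $|\beta|$. The series thus converges locally uniformly on $Q(p,r(p))\times\mathbb C^*$, as claimed.

Consequently, all real points of $Q(p,r(p))$ are regular whenever $p$ is. As $r$ is positive and continuous and $P$ is connected, every point of $P$ is regular.

If two of these polydiscs meet, their intersection is convex and contains real points. The corresponding functions agree there for $w\in X$, and hence for all $w$, because $X$ has an accumulation point in $\mathbb C^*$. The functions $U_p$ therefore define one holomorphic function $U$ on $V\times\mathbb C^*$, where $V=\bigcup_pQ(p,r(p))$.

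For large real $x$, the same identity argument gives $U(x,w)=e^{ikx\cdot d(w)}+u^s(x,w)$, with $u^s$ as in Lemma B.1. The Helmholtz equation persists throughout $P$ by analyticity, so $\Gamma\subseteq X_P$. ∎

### B. Proof of Proposition II.2

Consider triples of rational balls $B_1,B_2\subset B\subset P$ such that $u^P_e$ has no zero in $B$ for some $e\in\Gamma$. Let $N(B,B_1,B_2)$ be the set of $d\in\Gamma$ for which $u_d^P$ has a zero on every path in $B$ from $B_1$ to $B_2$. Let $N_P$ be the union of these sets.

Suppose that $u_d^P$ vanishes on $\Sigma$, while $u_e^P(x)\ne0$ for some $x\in\Sigma$ and $e\in\Gamma$. Choose a small rational ball $B\ni x$ in which $\Sigma$ is a graph and $u^P_e$ has no zero. Choosing $B_1$ and $B_2$ on opposite sides of the graph shows that $d\in N_P$. It therefore suffices to prove that each $N(B,B_1,B_2)$ is countable.

Fix a triple, and fix $w_0$ with $|w_0|=1$ such that $u^P_{d(w_0)}$ has no zero in $B$.

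*Step 1: Reduction to two complex variables.* Take a continuous path $\gamma_0:[1,\infty)\to P$ that runs within $B$ from $B_1$ to $B_2$ for $t\in[1,2]$ and equals $te_1$ for large $t$. Its image has positive distance from $\mathbb R^n\setminus P$. The function $\tau\mapsto\gamma_0(1/\tau)-e_1/\tau$ extends continuously to $[0,1]$. Approximating it uniformly by a real polynomial map $g$, we obtain a path

$$\gamma(t)=te_1+g(1/t),\qquad t\ge1,$$

in $P$ that still runs within $B$ from $B_1$ to $B_2$ for $t\in[1,2]$.

Let $U$ be the extension from Proposition II.1, and set $F(t,w)=U(\gamma(t),w)$. By Lemma B.1 ii), $F$ extends holomorphically to $\mathcal T\times\mathbb C^*$, where

$$\mathcal T=\{\operatorname{Re}t>T\}\cup\{\operatorname{Re}t>1-\delta,\ |\operatorname{Im}t|<\delta\}$$

for large $T$ and small $\delta>0$. The function

$$F^*(t,w)=\overline{F(\bar t,1/\bar w)}$$

is holomorphic on the same domain and equals $\overline{F(t,w)}$ when $t$ is real and $|w|=1$.

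Let $Y=\{F=F^*=0\}$. Since $F(1,w_0)\ne0$, Lemma C.2 shows that $Y$ consists of countably many isolated points, vertical curves $\{t_0\}\times\mathbb C^*$, and a closed union $Y'$ of nonvertical irreducible curves.

If $d(w)\in N(B,B_1,B_2)$, then $(t,w)\in Y$ for some $t\in[1,2]$. This point is not on a vertical curve of $Y$, because $F(t,w_0)\ne0$. Hence countability follows once we show that $Y'=\emptyset$.

*Step 2: $Y'$ has no points with large $\operatorname{Re}t$.* For $\operatorname{Re}t>T$, Lemma B.1 ii) gives

$$\begin{aligned}
|F-e^{ik\gamma(t)\cdot d(w)}|&\le C|t|^{-1/2}e^{-k\operatorname{Im}t+C\langle w\rangle},\\
|F^*-e^{-ik\gamma(t)\cdot d(w)}|&\le C|t|^{-1/2}e^{k\operatorname{Im}t+C\langle w\rangle}.
\end{aligned}\tag{4}$$

Put

$$h(t,w)=t\Big(\frac b2(w+w^{-1})-1\Big).$$

Then $\gamma(t)\cdot d(w)=t+h+O(\langle w\rangle)$. At a point of $Y$, take logarithms in both inequalities of (4). Together they give

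$$k|\operatorname{Im}h|+\tfrac12\log|t|\le C\langle w\rangle.\tag{5}$$

In particular, $\langle w\rangle$ is large when $|t|$ is large. Since $|w+w^{-1}|\ge\langle w\rangle-2$, we can choose $T_1>T$ such that, on $Y\cap\{\operatorname{Re}t\ge T_1\}$,

$$|h|\ge\tfrac b4|t|\langle w\rangle\qquad\text{and}\qquad|\operatorname{Im}h|\le\tfrac12|h|,$$

where the second inequality uses (5) again. On this set, therefore,

$$\operatorname{Re}(h^2)\ge\tfrac12|h|^2\ge\tfrac{b^2}{32}|t|^2\langle w\rangle^2.\tag{6}$$

Suppose that $Y'$ has a point with $\operatorname{Re}t>T_1$. Choose $\lambda>0$ so large that

$$\psi(t,w)=\operatorname{Re}\big(\lambda(t-T_1)-h(t,w)^2\big)$$

is positive at that point. By (6), the set $Y'\cap\{\operatorname{Re}t\ge T_1,\ \psi\ge0\}$ is compact in $\mathbb C\times\mathbb C^*$ and does not meet $\{\operatorname{Re}t=T_1\}$.

Among the maximizers of $\psi$ on this set, take one, $(t_1,w_1)$, with the largest $\operatorname{Re}t$. By Lemma C.2, $Y'$ contains a holomorphic disc $\sigma\mapsto(t_1+\sigma^m,\omega(\sigma))$ with $\omega(0)=w_1$. Along this disc, $\psi$ is harmonic with a local maximum at $0$, so it is constant. But $\operatorname{Re}(t_1+\sigma^m)$ takes values greater than $\operatorname{Re}t_1$, a contradiction.

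*Step 3: $Y'$ is empty.* This step is a form of Tsuji's theorem on the values omitted by the projection of an analytic curve (see [20]). We include a proof.

The zero set $Z$ of $F(\cdot,w_0)$ is discrete in $\mathcal T$, so $\mathcal T\setminus Z$ is connected. Put $\eta(w)=w/(w-w_0)^2$ and

$$\varphi(t)=\sup\{\log|\eta(w)|:(t,w)\in Y'\},\qquad t\in\mathcal T\setminus Z,$$

with $\sup\emptyset=-\infty$. The set $Y'$ is closed, and $\eta(w)\to0$ as $w\to0$ or $w\to\infty$. Over each compact subset of $\mathcal T\setminus Z$, the points of $Y'$ stay away from $w=w_0$. Thus $\varphi$ is upper semicontinuous with values in $[-\infty,\infty)$, and the supremum is attained whenever it is finite.

Suppose that it is attained at $(t_1,w_1)$, and take a disc through this point as in Step 2. Then

$$\varphi(t_1+\sigma^m)\ge\log|\eta(\omega(\sigma))|$$

for small $\sigma$, with equality at $\sigma=0$. The right-hand side is harmonic. Averaging over small circles gives the sub-mean inequality at $t_1$, so $\varphi$ is subharmonic.

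By Step 2, $\varphi=-\infty$ on a nonempty open set, and hence on all of $\mathcal T\setminus Z$. Therefore $Y'\subseteq Z\times\mathbb C^*$. Since $Y'$ is a union of nonvertical curves, it is empty. ∎

## V. Proof of Theorem III.1

We use the following observation.

$(*)$ Let $Z\subseteq S$ be measurable, and suppose that every circle either lies in $Z$ or meets $Z$ in a polar set. Then $Z=S$ or $Z$ has measure zero.

Indeed, if $e\notin Z$, it suffices to integrate over the great circles through $e$.

Let $\mathcal H(P)$ be the Polish space of solutions on $P$ with locally uniform convergence. The set $\{(d,u_d^P):d\in X_P\}$ is closed in $S\times\mathcal H(P)$. By Lemma C.3, $X_P$ is measurable, and $d\mapsto u^P_d$ is Borel if $X_P=S$. Proposition II.1 and $(*)$ show that each $X_P$ either equals $S$ or has measure zero.

Suppose that the tuples $\mathbf d=(d_1,\dots,d_n)$ admitting a competitor $D_{\mathbf d}\ne D$ do not form a null set. For each $P$ with $X_P\ne S$, remove the tuples with $d_1\in X_P$. For each $P$ with $X_P=S$, remove the exceptional tuples of Proposition III.1. Only a null set has been removed. By Lemma IV.1 i), there is a set $\Lambda$ of remaining tuples, of positive outer measure, whose competitors lie in one class that does not contain $D$.

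Let $\mathbf d,\mathbf d'\in\Lambda$, and let $v$ be the total field of $D_{\mathbf d'}$ for $d_1'$. Every $P\in\mathcal P$ disjoint from $D_{\mathbf d'}$ satisfies $d'_1\in X_P$, and hence $X_P=S$. Thus all $u_{d_j}$ continue to $\mathbb R^n\setminus D_{\mathbf d'}$.

These continuations agree with the total fields of $D_{\mathbf d}$ on the connected complement of $D_{\mathbf d}\cup D_{\mathbf d'}$. Their normal derivatives therefore vanish on $\partial D_{\mathbf d}\setminus D_{\mathbf d'}$. By Proposition III.1, so does $\partial_\nu v$.

Lemma IV.2 now gives a Lipschitz obstacle $K\ne D$ with $A_K(\cdot,d_1)=A_D(\cdot,d_1)$ for all $\mathbf d\in\Lambda$. These first coordinates do not form a null set, which contradicts Lemma B.2 ii). ∎

### A. Proof of Proposition III.1

The exceptional tuples are those for which there exist a $C^1$ embedding of the closed $(n-1)$-ball into $P$ and a direction $e$ violating the assertion. They form the projection of a Borel subset of a Polish space, so they form a measurable set by Lemma C.3. By Fubini's theorem, it suffices to fix linearly independent $d_1,\dots,d_{n-1}$ and prove the assertion for almost every $d_n$.

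As in the treatment of nonanalytic Neumann boundaries in [12], we use $n-1$ waves to confine $\Sigma$ to an analytic set. Write $v_j=u^P_{d_j}$ and

$$J=\det(\nabla\bar v_1,\nabla v_1,\dots,\nabla v_{n-1}).$$

The real normal to $\Sigma$ annihilates every column, so $J=0$ on $\Sigma$.

We show that $J\not\equiv0$. The pattern $A_D(\cdot,d_1)$ is real analytic. It is not identically zero, since otherwise the total field would be the plane wave and $\nu\cdot d_1$ would vanish on all of $\partial D$. Choose $\theta\in S$ outside $\operatorname{span}(d_1,\dots,d_{n-1})$ with $A_D(\theta,d_1)\ne0$, and put

$$\epsilon(r)=r^{-(n-1)/2}e^{ikr(1-\theta\cdot d_1)}A_D(\theta,d_1).$$

The expansion (1) may be differentiated. At $x=r\theta$ it gives

$$\frac{\nabla v_1}{v_1}=ikd_1+ik\epsilon(r)(\theta-d_1)+o(|\epsilon(r)|),\qquad\frac{\nabla v_j}{v_j}=ikd_j+o(1).$$

Let $r\to\infty$ through values for which $i\epsilon(r)$ is real. After rescaling, the real part of $\nabla v_1/v_1$ tends to $\theta-d_1$, and its imaginary part tends to $d_1$. Since $\theta-d_1,d_1,\dots,d_{n-1}$ form a basis, $J(r\theta)\ne0$ for large such $r$.

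The real analytic function $f=|J|^2$ therefore vanishes to finite order at each of its zeros. Every zero thus lies in a set $\{\partial^\beta f=0,\ \nabla\partial^\beta f\ne0\}$. Consequently, $\{J=0\}$ is covered by countably many connected real analytic hypersurfaces $H_i\subset P$, which do not depend on $d_n$.

For fixed $x\in P$ and $\nu\in\mathbb R^n$, the function $e\mapsto\nu\cdot\nabla u^P_e(x)$ is Borel on $S$, and it is real analytic on each circle by Proposition II.1. By $(*)$, its zero set is $S$ or has measure zero. The same alternative then holds for

$$Z_i=\{e\in S:\partial_\nu u_e^P=0\text{ on }H_i\}.$$

Take $d_n$ outside all those $Z_i$ that have measure zero, and let $\Sigma$ be as in the statement. Each $H_i$ is $\sigma$-compact, so by Baire's theorem every nonempty open part of $\Sigma$ contains an open piece of some $H_i$. On this piece $\partial_\nu u^P_{d_n}=0$, and analyticity gives $d_n\in Z_i$. Hence $Z_i=S$. For every $e\in S$, the function $\partial_\nu u_e^P$ thus vanishes on a dense subset of $\Sigma$, and by continuity on all of $\Sigma$. ∎

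## Appendix A. Proof of Lemma IV.1

Fix a countable dense set of rotations. A *box* is a set $Z=\{|y'|<r,\ |y_n|<2h\}$ in coordinates $y=O(x-x_0)$, where $O$ is one of these rotations and $x_0,r,h$ are rational.

Consider data consisting of $P\in\mathcal P$, a finite union $I$ of rational balls, boxes $Z_1,\dots,Z_l$ with $l\ge1$, and $L\in\mathbb N$. We require that $P$, $I$, and the boxes cover $\mathbb R^n$, and that $P$ meet the part $\{y_n>h_j\}$ of each $Z_j$. There are countably many such data. The associated class consists of the compact sets $K$ with $K\cap P=\emptyset$, $I\subseteq K$, and

$$K\cap Z_j=\{y\in Z_j:y_n\le f_j(y')\},\qquad j=1,\dots,l,$$

for $L$-Lipschitz functions $f_j$ satisfying $|f_j|\le h_j$.

Each such $K$ is an obstacle. Indeed, its boundary lies in the boxes, and its complement is the union of $P$ and the connected sets $Z_j\setminus K$, each of which meets $P$.

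Conversely, let $D'$ be an obstacle. Being a Lipschitz graph is stable under small rotations, so finitely many boxes of the required kind cover $\partial D'$. The rest of $D'$ is a compact subset of its interior and is covered by some $I\subseteq D'$. The rest of its complement is closed and is covered by some $P$ disjoint from $D'$, which we enlarge to meet the upper part of each box. Thus $D'$ lies in a class.

If $D\ne D'$, then either a point of $D$ lies outside $D'$, or an interior point of $D'$ lies outside $D$. Enlarging $P$ in the first case, or $I$ in the second, to contain this point proves i).

Taking the closure of a union replaces the functions $f_j$ by their suprema, which obey the same bounds. This proves ii) and iii). The Arzelà–Ascoli theorem gives iv). ∎

**Lemma A.1.** Let $\mathcal K$ be the Polish space of nonempty compact subsets of $\mathbb R^n$. The set of pairs $(D,d)$ with $D$ an obstacle and $d\in E(D)$ is measurable for every completed finite Borel measure on $\mathcal K\times S$. Each $E(D)$ is measurable.

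*Proof.* For a given class, consider the triples $(D,d,u)\in\mathcal K\times S\times C(\mathbb R^n)$ in which $D$ belongs to the class and $u$ is its sound-soft total field for $d$, extended by zero. They form a closed set. Indeed, the class is compact, and vanishing on $D$, the equation off $D$, and the representation (7) all pass to locally uniform limits.

Now take two such triples with the same $d$, and impose $D\ne D'$ and $u=u'$ on $\{|x|\ge R\}$. This defines a Borel set. The set in question is the union of its projections over all pairs of classes and all $R\in\mathbb N$. Lemma C.3 applies to this union and to its sections. ∎

## Appendix B. Tools from Scattering Theory

We use the following standard facts [2], [21]. The exterior Dirichlet and Neumann problems for a Lipschitz obstacle are uniquely solvable in $H^1_{\rm loc}$, with bounded dependence on the boundary data. Sound-soft total fields are continuous up to the boundary. Conversely, a solution on an open set that vanishes continuously on its boundary is locally of class $H^1_0$. Sound-hard total fields of $C^2$ obstacles are $C^1$ up to the boundary. Far-field patterns are real analytic in both variables.

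If $D\subset\{|x|<R\}$, every radiating solution $v$ satisfies

$$v(x)=\int_{|y|=R}\big(v(y)\,\partial_{\nu(y)}\Phi(x-y)-\partial_\nu v(y)\,\Phi(x-y)\big)\,ds(y)\tag{7}$$

for $|x|>R$, where

$$\Phi(x)=\frac i4\Big(\frac k{2\pi r}\Big)^{(n-2)/2}H^{(1)}_{(n-2)/2}(kr),\qquad r=(x\cdot x)^{1/2}.$$

**Lemma B.1.** For either boundary condition and $w\in\mathbb C^*$, let $u^s(\cdot,w)$ be the field scattered by $D$ for the incident wave $e^{ikx\cdot d(w)}$.

i) Every real point $p$ with $|p|>R$ has a complex neighborhood $V$ such that $u^s$ extends holomorphically to $V\times\mathbb C^*$.

ii) Let $\gamma(t)=te_1+g(1/t)$, with $g$ a real polynomial map. For large $T$, the function $u^s(\gamma(t),w)$ extends holomorphically from real $t>T$ to $\{\operatorname{Re}t>T\}\times\mathbb C^*$, and

$$|u^s(\gamma(t),w)|\le C|t|^{-1/2}e^{-k\operatorname{Im}t+C\langle w\rangle}.$$

*Proof.* The incident wave is a holomorphic function of $w$ with values in $C^1(\{|x|\le R\})$, of norm at most $Ce^{C\langle w\rangle}$. By well-posedness and interior regularity, the Cauchy data of $u^s$ on $\{|y|=R\}$ are holomorphic in $w$ and obey a bound of the same form. Part i) follows from (7).

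For ii), note that $\gamma(t)-y=te_1+O(1)$, uniformly for $|y|=R$ and $|t|\ge1$. For large $T$, the square root $r$ of $(\gamma(t)-y)\cdot(\gamma(t)-y)$ thus has a holomorphic branch $r=t+O(1)$ on $\{\operatorname{Re}t>T\}$, with $\operatorname{Re}r\ge1$. In the half-plane $\operatorname{Re}r\ge1$, the Hankel function and its derivative at $kr$ are $O(|r|^{-1/2}e^{-k\operatorname{Im}r})$. Both kernels in (7) are therefore $O(|t|^{-1/2}e^{-k\operatorname{Im}t})$. ∎

**Lemma B.2** (Schiffer [3]; Kirsch and Kress [4]). Let $D\ne D'$ be obstacles. The set of $d$ with $A_D(\cdot,d)=A_{D'}(\cdot,d)$ is

i) finite if both are sound-soft;

ii) of measure zero if both are sound-hard.

*Proof.* We recall the classical arguments in a form valid for Lipschitz boundaries. Let $W$ be the unbounded component of $\mathbb R^n\setminus(D\cup D')$. Equal patterns give equal fields on $W$. After interchanging the obstacles if necessary, $W\ne\mathbb R^n\setminus D$. Then $\Sigma=\partial W\setminus D$ is a nonempty open part of $\partial D'$, and $G=\mathbb R^n\setminus(D\cup\overline W)$ is a nonempty bounded open set.

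In case i), the fields $u_d$ of $D$ for the directions in question vanish on $\partial G$. They are thus Dirichlet eigenfunctions of $G$ with eigenvalue $k^2$. They are linearly independent by unique continuation, because a nontrivial sum of plane waves does not tend to zero at infinity. The eigenspace is finite-dimensional, so there are finitely many such directions.

In case ii), suppose that the set is not null. By analyticity it equals $S$. For $y\in W$, Runge's theorem allows us to approximate $\Phi(\cdot-y)$ near $\mathbb R^n\setminus W$ by linear combinations of plane waves. The two obstacles thus scatter this point source identically on $W$. If $v(\cdot,y)$ is the field scattered by $D$, then

$$\nu(x)\cdot\nabla_x\big(\Phi(x-y)+v(x,y)\big)=0$$

for almost every $x\in\Sigma$. By continuity in $y$, there is a point $x\in\Sigma$ with a normal at which this holds for all $y\in W$. Let $y\to x$ along that normal. The first term is unbounded, whereas the second stays bounded because $x\notin D$. This is a contradiction. ∎

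## Appendix C. Tools from Complex Analysis and Measure Theory

We count the constant $-\infty$ as subharmonic. A subharmonic function on a connected open set that equals $-\infty$ on a nonempty open subset is identically $-\infty$. A subharmonic function on $\mathbb C^*$ that is bounded above is constant [22].

**Lemma C.1** [22, Theorem 3.4.3]. Let $s_j$ be subharmonic functions on an open subset of $\mathbb C$, locally uniformly bounded above. Let $s=\limsup_j s_j$, and let $s^*$ be its upper semicontinuous regularization. Then:

i) $s^*$ is subharmonic;

ii) $s=s^*$ outside a Borel set of capacity zero;

iii) if $s\le M$ and $\varepsilon>0$, then on each compact subset $s_j\le M+\varepsilon$ for all large $j$.

**Lemma C.2** [23, Chapter 1]. A proper analytic subset of a domain in $\mathbb C^2$ is a locally finite union of points and irreducible curves. If the first coordinate is not constant on such a curve, then through each of its points $(t_1,w_1)$ the curve contains a disc $\sigma\mapsto(t_1+\sigma^m,\omega(\sigma))$, with $m\ge1$, $\omega$ holomorphic near $0$, and $\omega(0)=w_1$.

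**Lemma C.3** [24, Theorems 14.12 and 21.10]. A map between Polish spaces with Borel graph is Borel. The projection of a Borel subset of a product of Polish spaces is measurable for every completed finite Borel measure.
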